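# The Weyl Bound for Modular Hecke *L*-Functions with a Dropping Conductor

Claude

*Autonomous unpublished manuscript*

Let $H_j(s)$ be the Hecke $L$-function of a Maass form on the full modular group, with spectral parameter $\kappa_j$. Its analytic conductor at $s=\frac12+it$ is $Q=(1+|t-\kappa_j|)(1+|t+\kappa_j|)$. The uniform bound $H_j(\frac12+it)\ll(\kappa_j+|t|)^{1/3+\varepsilon}$ of Jutila and Motohashi [9] has the Weyl strength $Q^{1/6+\varepsilon}$ only while $Q$ keeps its generic size. Once $|t|$ is within $\kappa_j^{1/3}$ of $\kappa_j$, it is no better than the convexity bound. There the best estimate known to us is Yang's $Q^{1/4-1/120+\varepsilon}$ [19]. We shall prove, unconditionally, that
$$
H_j(\tfrac12+it)\ll\big(Q^{1/6}+\kappa_j^{1/4}\big)Q^{\varepsilon}.
$$
Thus the Weyl bound persists until the conductor has dropped from $\kappa_j^2$ to $\kappa_j^{3/2}$. This is as far as an unamplified fourth moment can reach.

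The functional equation of Kuznetsov and Motohashi [16] turns the problem into one about a sum of $H_j(\frac12)^3H_j(\frac12+2it)$, over a range too short for the fourth moment of the last factor to be accessible. Using the non-negativity of central values, we split this sum into a fifth moment and a mixed cubic moment, which are estimated in Sections 3–5. The functional equation is applied in Sections 6–8, and the theorem is stated in Section 9.

CONVENTION: The constant $\varepsilon>0$ is arbitrarily small and $A>0$ is arbitrarily large. Both may change from line to line. In a sum modulo $c$, the symbol $a^*$ denotes the inverse of $a$, and $\sum^*$ runs over reduced classes.

**1.** We follow the normalizations of [15] and [16]. The spectrum of $\mathrm{PSL}_2(\mathbb Z)$ consists of objects $\psi$ of three kinds. Each has a spectral parameter $\kappa$, Hecke eigenvalues $\lambda(n)\ll n^{1/4+\varepsilon}$, and a mass.

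(i) The orthonormal Hecke–Maass forms
$$
\psi_j(x+iy)=\sqrt y\sum_{n\ne0}\varrho_j(n)K_{i\kappa_j}(2\pi|n|y)e(nx)\tag{1.1}
$$
have parity $\epsilon=\pm1$ and mass $\alpha_j=|\varrho_j(1)|^2/\cosh\pi\kappa_j$.

(ii) The Eisenstein series have $\kappa=r\in\mathbb R$, $\epsilon=1$, $\lambda(n)=d_r(n)=\sum_{ab=n}(a/b)^{ir}$, and mass $dr/(\pi|\zeta(1+2ir)|^2)$.

(iii) The holomorphic Hecke cusp forms of weight $2k$ have $\kappa=i(k-\frac12)$ and the positive masses $\alpha_{j,k}$ of [16, (5.16)].

Integration against these masses is denoted by $\mathbf S$, and by $\mathbf S'$ when (iii) is omitted. The range $|\kappa|\le K$ has total mass $\ll K^2$.

The $L$-function $H(s)=\sum\lambda(n)n^{-s}$ of $\psi$ satisfies $H(1-s)=\gamma(s)H(s)$, where $\gamma=\gamma^++\gamma^-$ and
$$
\begin{aligned}
\gamma^+(s)&=2(2\pi)^{-2s}\Gamma(s+i\kappa)\Gamma(s-i\kappa)\cos\pi s,\\
\gamma^-(s)&=2\epsilon(2\pi)^{-2s}\Gamma(s+i\kappa)\Gamma(s-i\kappa)\cosh\pi\kappa .
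\end{aligned}\tag{1.2}
$$
In case (iii), $\gamma^-=0$. We have $|\gamma(s)|=1$ on the critical line. For bounded $\mathrm{Re}\,s$, away from the poles,
$$
\gamma^\pm(s)\ll\big((1+|s+i\kappa|)(1+|s-i\kappa|)\big)^{\mathrm{Re}\,s-1/2}.\tag{1.3}
$$
In cases (i) and (ii) we have $H(\frac12)=\epsilon H(\frac12)\ge0$; for Maass forms the inequality is due to Katok and Sarnak [10]. From [8] and [9] we take
$$
\alpha_j\gg\kappa_j^{-\varepsilon},\qquad H_j(\tfrac12+it)\ll(\kappa_j+|t|)^{1/3+\varepsilon}.\tag{1.4}
$$
The spectral large sieve [15, Theorem 3.3] states that, for $1\le G\le T$,
$$
\sum_{|\kappa_j-T|\le G}\alpha_j\Big|\sum_{n\le N}a_n\lambda_j(n)\Big|^2\ll(TG+N)(TN)^\varepsilon\sum_{n\le N}|a_n|^2 .
$$
With the approximate functional equation it gives, for $0\le t\le2T$,
$$
\sum_{|\kappa_j-T|\le G}\alpha_j|H_j(\tfrac12+it)|^4\ll T^{1+\varepsilon}(G+|T-t|).\tag{1.5}
$$

Let $\Phi(s)$ be regular and rapidly decaying in $-2\le\mathrm{Re}\,s\le1$, and put $\varphi(x)=\int_{(1)}\Phi(s)x^{2s}ds$. Kuznetsov's sum formulas [15, Theorems 2.3 and 2.5] then read
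$$
\sum_{c\ge1}\frac{S(m,\pm n;c)}c\,\varphi\Big(\frac{\sqrt{mn}}c\Big)=\frac14\,\mathbf S\,\lambda(m)\lambda(n)\int_{(1)}\Phi(s)\gamma^\pm(s)\,ds.\tag{1.6}
$$

Finally, put $E(z_1,z_2;x)=\sum_{m_1,m_2\ge1}m_1^{-z_1}m_2^{-z_2}e(m_1m_2x)$. For $(a,c)=1$, the function $E(z_1,z_2;a/c)$ is meromorphic, with polar divisors $z_1=1$ and $z_2=1$. Its residue at $z_1=1$ is $c^{-z_2}\zeta(z_2)$. Estermann's functional equation [15, Lemma 3.7] is
$$
\begin{aligned}
E(z_1,z_2;a/c)&=c^{1-z_1-z_2}\sum_\pm g_\pm(z_1,z_2)E(1-z_1,1-z_2;\pm a^*/c),\\
g_\pm(z_1,z_2)&=\pm2(2\pi)^{z_1+z_2-2}\Gamma(1-z_1)\Gamma(1-z_2)\cos\tfrac12\pi(z_1\mp z_2).
\end{aligned}\tag{1.7}
$$

**2.** In Sections 2–5, $K$ is large, all lengths are bounded by fixed powers of $K$, and *negligible* means $O(K^{-A})$.

Call $W$ *flat* if it is supported in a fixed compact part of $(0,\infty)$ and $W^{(\nu)}\ll_\nu K^{\varepsilon(\nu+1)}$. Its Mellin transform satisfies $\tilde W(s)\ll K^\varepsilon(1+|s|K^{-\varepsilon})^{-A}$ in vertical strips. The letter $W$ will denote flat functions, not necessarily the same at each occurrence.

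By Mellin inversion, a flat function of several variables is, up to a negligible error, an integral of products of flat functions of one variable, against a measure of total mass $\ll K^\varepsilon$. In proving an upper bound we may therefore split sums dyadically and separate the variables. We then say that the sum *reduces* to the resulting pieces.

We need two consequences of Section 1. The first is that to each flat $W$ there corresponds a flat $W_1$ such that
$$
\mathbf S'\,\epsilon\,W(|\kappa|/K)\lambda(m)\lambda(n)=K\sum_{c\ge1}\frac{S(m,-n;c)}cW_1\Big(\frac{\sqrt{mn}}{cK}\Big)+O(K^{-A}).\tag{2.1}
$$
To see this, use the minus case of (1.6) with $\varphi(x)=KW_1(x/K)$. For $|\kappa|\le K^{1/2}$ the integral is negligible, by a shift to the right. For other $\kappa$ we truncate it at $|s|=|\kappa|^{1/10}$ and use Stirling's expansion
$$
\gamma^-(s)\sim\epsilon\Big(\frac{|\kappa|}{2\pi}\Big)^{2s-1}\Big(1+\sum_{\nu\ge1}p_\nu(s)\kappa^{-2\nu}\Big),
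$$
where $p_\nu$ is a polynomial of degree at most $3\nu$. The spectral weight is thus
$$
\epsilon\,\frac{\pi K}{2|\kappa|}\,(W_1+K^{-2}W_2)\Big(\frac{|\kappa|}{2\pi K}\Big)+O\big((K+|\kappa|)^{-A}\big),
$$
where $W_2$ is flat and supported in the support of $W_1$. Choose $W_1$ to match the leading term, and remove the remainder by finitely many repetitions. This gives (2.1).

The second is the Voronoi formula. For $v\ge0$ and $(a,c)=1$, (1.7) gives
$$
\sum_n\frac{d_v(n)}{\sqrt n}e\Big(\frac{an}c\Big)W\Big(\frac nN\Big)=P+\sum_\pm\sum_n\frac{d_v(n)}{\sqrt n}e\Big(\pm\frac{a^*n}c\Big)V_\pm\Big(\frac{nN}{c^2}\Big),\tag{2.2}
$$
where
$$
V_\pm(y)=\frac1{2\pi i}\int_{(0)}\tilde W(u)\,g_\pm(\tfrac12+u+iv,\tfrac12+u-iv)\,y^u\,du.
$$
The polar term $P$ is independent of $a$, and $P\ll K^\varepsilon\sqrt N/c$.

If $v=0$, shift the contour to $\mathrm{Re}\,u=-A$ or to $\frac12-\varepsilon$. Then $V_\pm(y)$ is seen to decay rapidly beyond $y=K^\varepsilon$, and to be $\sqrt Y$ times a flat function on a dyadic range $y\asymp Y\le K^\varepsilon$.

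If $v\ge K$, then $P$ and $V_-$ are negligible, while $g_+\ll v^{-2\mathrm{Re}\,u}$ for $|u|\le K^\varepsilon$. Hence $V_+$ is flat on dyadic ranges, and negligible unless $y=v^2K^{O(\varepsilon)}$.

**3.** We claim that, for $1\le K\le\tau^{3/4}$,
$$
\mathop{\mathbf S'}_{|\kappa|\le K}H(\tfrac12)\,|H(\tfrac12+i\tau)|^2\ll(K^2+\tau)\tau^\varepsilon.\tag{3.1}
$$
The range $|\kappa|\le\tau^{1/6}$ is covered by (1.4), (1.5) and Weyl's bound for $\zeta$. As the terms are non-negative, it suffices to treat the sum with a weight $W(|\kappa|/K)\ge0$, where $K\gg\tau^{1/6}$.

For $|\kappa|\asymp K$ we have, with negligible errors,
$$
H(\tfrac12)=\frac{\epsilon}{2\pi i}\int_{(1)}H(\tfrac12+u)K^{(2+\varepsilon)u}e^{u^2}\frac{du}u,
$$
$$
|H(\tfrac12+i\tau)|^2=\frac1{2\pi i}\int_{(1)}\Big\{\tau^{2u}+\tau^{-2u}\prod_\pm\gamma^+(\tfrac12+u\pm i\tau)\Big\}\zeta(1+2u)\sum_n\frac{d_\tau(n)\lambda(n)}{n^{1/2+u}}\,e^{u^2}\frac{du}u .
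$$
Here $\gamma^-$ is exponentially small at height $\tau$, and the poles in the Eisenstein case are suppressed by $e^{u^2}$. For $|u|\le\log K$, the expression in braces is $\tau^{2u}$ times a function of $|\kappa|/K$ that is flat on the support of $W$.

By (2.1) our sum therefore reduces to
$$
K\sum_c\frac1cW\Big(\frac cC\Big)\sum_{l,n}\frac{d_\tau(n)}{\sqrt{ln}}W\Big(\frac lL\Big)W\Big(\frac nN\Big)S(n,-l;c),\tag{3.2}
$$
where $L\le K^{2+\varepsilon}$, $N\le\tau^{2+\varepsilon}$ and $C=\sqrt{LN}/K$. If $C\le K^\varepsilon$, this is trivially $\ll K^{2+\varepsilon}$. We may thus suppose that $c>1$ throughout.

Open the Kloosterman sum, apply (2.2) to the sum over $n$, and apply Poisson summation to the sum over $l$. The latter gives
$$
\sum_ll^{-1/2}W(l/L)e(-a^*l/c)=\sqrt L\sum_{h\equiv a^*\,(c)}\int_0^\infty x^{-1/2}W(x)e(-hLx/c)\,dx,
$$
and $h=0$ does not occur. So (3.2) reduces to
$$
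\frac{K\sqrt L}C\sum_{(c,h)=1}W\Big(\frac cC\Big)W\Big(\frac hB\Big)\sum_n\frac{d_\tau(n)}{\sqrt n}W\Big(\frac n{N_1}\Big)e\Big(\pm\frac{hn}c\Big),\tag{3.3}
$$
where $1\ll B\le K^\varepsilon C/L$ and $N_1=K^{O(\varepsilon)}L(\tau/K)^2$.

The size $Y=BN_1/C$ of the phase satisfies $\tau^{1/5}\le Y\le K^\varepsilon(\tau/K)^2$. For $x\asymp Y$, Mellin inversion gives $e(\pm x)=\int F(r)x^{-ir}dr$. Here $F(r)\ll Y^{-1/2}$ by the second derivative test, and only $|r|\asymp Y$ contributes more than a negligible amount. Put
$$
Z(r)=\Big(1+\int_{|v|\le K^\varepsilon}|\zeta(\tfrac12+ir+iv)|^2dv\Big)^{1/2}.
$$
For $|r|\asymp Y$ we have
$$
\sum_{(c,h)=1}W(c/C)W(h/B)(h/c)^{-ir}\ll K^\varepsilon\min\big(\sqrt{BC}\,Z(r)^2,\ B\sqrt Y\big).\tag{3.4}
$$
Indeed, remove the coprimality condition by Möbius inversion. For the first bound, express both sums as integrals of $\zeta$ over the critical line. For the second, estimate the sum over $h$ trivially and express that over $c$ as an integral over the imaginary axis. The pole of $\zeta$ contributes negligibly, since $r$ is large.

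In the same way,
$$
\sum_nd_\tau(n)n^{-1/2-ir}W(n/N_1)\ll K^\varepsilon Z(r+\tau)Z(r-\tau),\tag{3.5}
$$
apart from a polar term $O(K^\varepsilon\sqrt{N_1})$, which is present only if $\big||r|-\tau\big|\le K^\varepsilon$.

The fourth moment of $\zeta$ gives $\int_{-X}^XZ(r)^4dr\ll X(XK)^\varepsilon$ for $X\ge1$. By Hölder's inequality and the first bound in (3.4), the right side of (3.5) contributes to (3.3) at most
$$
K^{1+\varepsilon}\frac{\sqrt L}C\sqrt{BC}\,(Y+\tau)^{1/2}\ll K^\varepsilon(\tau+K\sqrt\tau).
$$
The polar term occurs only when $Y\asymp\tau$. By the second bound in (3.4), it contributes
$$
\ll K^{1+\varepsilon}\frac{\sqrt L}CB\sqrt{N_1}=K^{1+\varepsilon}(LBY/C)^{1/2}\ll K^{1+\varepsilon}\sqrt\tau .
$$
Since $K\sqrt\tau\le K^2+\tau$, this proves (3.1).

**4.** The fifth moment will bring in the exceptional eigenvalues $\frac14-\theta^2$ of the groups $\Gamma_0(q)$. By Selberg's theorem, $0<\theta\le\frac14$. We show here that they cause no loss on average over $q$.

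Let $q=q_1q_2$ with $(q_1,q_2)=1$. Let $f$ run over an orthonormal basis of exceptional Maass forms on $\Gamma_0(q)$, with coefficients $\varrho_f(n)$ as in (1.1). For $X\ge1$ and arbitrary sequences $(a_m)_{m\le M}$ and $(b_n)_{n\le N}$, we have
$$
\begin{aligned}
&\sum_{m,n}a_mb_n\sum_{\substack{q_1|c\\(c,q_2)=1}}\frac{S(mq_2^*,\pm n;c)}{c\sqrt{q_2}}W\Big(\frac{X\sqrt{mn}}{c\sqrt{q_2}}\Big)\\
&\quad=\sum_f\beta_f\sum_ma_m\overline{\varrho_f(m)}\sum_nb_n\varrho_{f'}(n)
+O\Big(K^\varepsilon\Big(1+\frac Mq\Big)^{1/2}\Big(1+\frac Nq\Big)^{1/2}\|a\|_2\|b\|_2\Big).
\end{aligned}\tag{4.1}
$$
Here $\beta_f\ll K^\varepsilon X^{2\theta_f}$. The map $f\mapsto f'$ is an Atkin–Lehner involution, composed with the reflection in the minus case, so it is unitary on each eigenspace. If $q_2=1$, the sign is plus, $W\ge0$ is fixed and non-zero, and $X$ is large, then $f'=f$ and $\beta_f\gg X^{2\theta_f}$.

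This is the sum formula of Deshouillers and Iwaniec for the cusps $\infty$ and $1/q_1$, with the regular spectrum estimated by their large sieve. See [6, Theorems 1 and 2, Lemma 7.1, Section 8], and [12] for the choice of scaling matrices.

Let $g$ run over the $L^2$-normalized exceptional newforms of level $q$, and put
$$
\mathcal N_q(X;v)=\sum_gX^{2\theta_g}|\varrho_g(1)|^2|L(\tfrac12+iv,g)|^4,\qquad
\mathcal E(R,X;v)=\sum_{q\le R}\mathcal N_q(X;v).
$$
With $d\nu(v)=(1+|v|K^{-\varepsilon})^{-A}dv$, put also
$$
\mathcal F(l,X)=\sum_{q|l}\frac ql\int\mathcal N_q(X;v)\,d\nu(v).
$$
Summing over the multiples of $q$, we see that
$$
\sum_{l\le R}\mathcal F(l,X)\ll K^\varepsilon\int\mathcal E(R,X;v)\,d\nu(v).\tag{4.2}
$$

If $f$ runs over the exceptional forms of level $l$, and $k,k'$ divide $l$, then
$$
\sum_fX^{2\theta_f}\Big|\sum_n\frac{d(k'n)}{\sqrt n}\varrho_f(kn)W\Big(\frac nN\Big)\Big|^2\ll K^\varepsilon k\,\mathcal F(l,X).\tag{4.3}
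$$
The left side does not depend on the basis, and we use the one in [4, Section 5]. In it, each newform $g$ of level $q|l$ gives rise to at most $d(l)$ forms, with
$$
\varrho_f(n)=\varrho_g(1)\sum_{b|(n,l)}\xi_f(b)\sqrt b\,\lambda_g(n/b),\qquad\xi_f(b)\ll l^\varepsilon(q/l)^{1/2}.
$$
Write $b_1=b/(b,k)$ and $k_1=k/(b,k)$. Then
$$
\sum_n\frac{d(k'n)\varrho_f(kn)}{n^s}=\varrho_g(1)\sum_{b|l}\xi_f(b)\frac{\sqrt b}{b_1^{s}}\sum_n\frac{d(k'b_1n)\lambda_g(k_1n)}{n^s}.
$$
The inner series is $L(s,g)^2/\zeta(2s)$ times a product over the primes dividing $l$. As $|\lambda_g(n)|\le d(n)n^{1/4}$, this product is regular and $\ll l^\varepsilon k_1^{1/4}$ for $\mathrm{Re}\,s\ge\frac12$. Also $(b,k)^{1/2}k_1^{1/4}\le\sqrt k$. Mellin inversion on $\mathrm{Re}\,s=\frac12$ now gives (4.3).

We claim that for each $\beta>1$ there is a $B$ such that
$$
\mathcal E(K,K;v)\ll K^\beta(1+|v|)^B.\tag{4.4}
$$
Let $X\le K$ be large, let $|v|\le K^\varepsilon$, and consider the levels $q\asymp R\le K$. By the approximate functional equation for $L(s,g)^2$, their contribution to $\mathcal E(K,X;v)$ reduces to
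$$
\sum_{q\asymp R}\sum_gX^{2\theta_g}\Big|\sum_nb_n\varrho_g(n)\Big|^2,\qquad b_n=\frac{d(n)}{\sqrt n}W\Big(\frac nN\Big),\quad N\le RK^\varepsilon.
$$
The positive case of (4.1) bounds this by a constant times
$$
RK^\varepsilon+\Big|\sum_{q,l}W\Big(\frac qR\Big)\sum_{m,n}\overline{b_m}\,b_n\frac{S(m,n;ql)}{ql}W\Big(\frac{X\sqrt{mn}}{ql}\Big)\Big|.
$$
Here $l\asymp NX/R\le XK^\varepsilon$. We now regard $l$ as the level. For fixed $l$, the factor $W(q/R)$ is a flat function of $m/N$, $n/N$ and $X\sqrt{mn}/(ql)$, and we separate these variables. By (4.1) and (4.3), the terms with a given $l$ contribute $\ll K^\varepsilon(1+N/l+\mathcal F(l,X))$. Hence (4.2) gives
$$
\mathcal E(K,X;v)\ll K^{1+\varepsilon}+K^\varepsilon\int\mathcal E(XK^\varepsilon,X;u)\,d\nu(u).\tag{4.5}
$$

The bound (4.4) holds trivially for some large $\beta$. Suppose it holds for a given $\beta>1$, and take $X=K^{1/\beta}$ in (4.5), with $\varepsilon$ small in terms of $\beta$ and $B$. For $|v|\le K^\varepsilon$, Selberg's bound gives
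$$
\mathcal E(K,K;v)\le(K/X)^{1/2}\mathcal E(K,X;v)\ll K^{1+(\beta-1)/2+\varepsilon}.
$$
The range $|v|>K^\varepsilon$ is covered by increasing $B$. Thus (4.4) holds with any exponent exceeding $1+\frac12(\beta-1)$, and iteration proves the claim. In particular,
$$
\sum_{l\le K^{1+\varepsilon}}\mathcal F(l,K)\ll K^{1+\varepsilon}.\tag{4.6}
$$

**5.** We can now show that
$$
\mathop{\mathbf S'}_{|\kappa|\le K}H(\tfrac12)^5\ll K^{2+\varepsilon}.\tag{5.1}
$$
Again we insert a weight $W(|\kappa|/K)$. For $k=1,2$ we have, with a negligible error,
$$
H(\tfrac12)^k=\frac1{2\pi i}\int_{(1)}H(\tfrac12+u)^k\big\{K^{ku}+K^{-ku}\gamma^-(\tfrac12+u)^k\big\}e^{u^2}\frac{du}u .
$$
We use this twice with $k=2$, where the parity drops out, and once with $k=1$. In the latter case we replace $K^u$ by $\epsilon K^u$. This affects only the odd forms, for which the other factors vanish.

The Hecke relations give $H(s)^2=\zeta(2s)\sum d(m)\lambda(m)m^{-s}$ and
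$$
H(s_1)H(s_2)^2=\zeta(2s_2)\zeta(s_1+s_2)^2\sum_{l,n}\frac{d(n)\lambda(ln)}{l^{s_1}n^{s_2}}\prod_{p|l}(1-p^{-2s_2}).
$$
By (2.1), the moment reduces to $\sum_{l\le K^{1+\varepsilon}}l^{-1/2}|\mathcal A_l|$, where
$$
\mathcal A_l=K\sum_c\frac1cW\Big(\frac cC\Big)\sideset{}{^*}\sum_{a\bmod c}\mathcal V_M\Big(\frac ac\Big)\mathcal V_N\Big(-\frac{la^*}c\Big),\qquad
\mathcal V_M(x)=\sum_m\frac{d(m)}{\sqrt m}W\Big(\frac mM\Big)e(mx),
$$
with $M,N\le K^{2+\varepsilon}$ and $C=\sqrt{lMN}/K$. In view of (4.6), it is enough to prove
$$
\mathcal A_l\ll K^{2+\varepsilon}l^{-1/2}+K^{1+\varepsilon}l^{1/2}\big(1+\mathcal F(l,K)\big).\tag{5.2}
$$

Put $D=(c,l)$, and apply (2.2) to the two factors, with moduli $c$ and $c/D$. Writing $\mathcal V=P+\mathcal V^*$, we have
$$
\mathcal V_M\mathcal V_N=P_M\mathcal V_N+\mathcal V_MP_N-P_MP_N+\mathcal V_M^*\mathcal V_N^*,
$$
where $P_M\ll K^\varepsilon\sqrt M/c$ and $P_N\ll K^\varepsilon D\sqrt N/c$. The Ramanujan sum $S(n,0;c)$ is at most $(n,c)$ in absolute value. So each of the first three terms, summed over $a$, is $\ll K^\varepsilon D\sqrt{MN}/c$. Together they contribute $\ll K^{1+\varepsilon}\sqrt{MN}/C$, which is the first term of (5.2).

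For the last term, let $l_1$ be the product of those prime powers $p^k\,\|\,l$ which divide $c$. Put $l_2=l/l_1$, $b=(c,l_2)$ and $c=bc_1$. There are $O(K^\varepsilon)$ triples $(l_1,l_2,b)$. For each of them, $D=bl_1$, and $c_1$ runs over all integers with $l_1|c_1$ and $(c_1,l_2)=1$. By the Chinese remainder theorem,
$$
\sideset{}{^*}\sum_{a\bmod c}e\Big(\frac{a^*m}c\pm\frac{a(l/D)^*n}{c/D}\Big)=S(m,0;b)\,S(ml_2^*,\pm l_1n;c_1).
$$

Restrict the dual variables to $m\asymp M_1$ and $n\asymp N_1$, and put $y_1=M_1M/C^2$ and $y_2=D^2N_1N/C^2$. We may assume that $y_1,y_2\le K^\varepsilon$. Then
$$
M_1\ll lK^\varepsilon,\qquad l_1N_1\ll lK^\varepsilon,\qquad\frac{c_1\sqrt{l_2}}{\sqrt{ml_1n}}\asymp X=\frac K{\sqrt{y_1y_2}} .
$$
This part of $\mathcal A_l$ reduces to $Kb^{-1}(l_2y_1y_2)^{1/2}$ times the left side of (4.1), with $q_1=l_1$, $q_2=l_2$ and
$$
a_m=\frac{d(m)}{\sqrt m}S(m,0;b)W\Big(\frac m{M_1}\Big),\qquad b_{l_1n}=\frac{d(n)}{\sqrt n}W\Big(\frac n{N_1}\Big),
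$$
the second sequence being supported on the multiples of $l_1$.

The error term in (4.1) is $\ll K^\varepsilon b$. In the exceptional part we have $X^{2\theta_f}\ll K^{2\theta_f+\varepsilon}(y_1y_2)^{-1/4}$. Insert $S(m,0;b)=\sum_{k|(m,b)}k\mu(b/k)$, and apply Cauchy's inequality and (4.3). This bounds the exceptional part by
$$
K^\varepsilon(y_1y_2)^{-1/4}\,b\sqrt{l_1}\,\mathcal F(l,K).
$$
We obtain (5.2), and hence (5.1).

Since $H(\frac12)\ge0$, we may write
$$
H(\tfrac12)^3|H(\tfrac12+i\tau)|=H(\tfrac12)^{5/2}\cdot H(\tfrac12)^{1/2}|H(\tfrac12+i\tau)|.
$$
Cauchy's inequality, (3.1) and (5.1) now yield the estimate on which the rest depends:
$$
\mathop{\mathbf S'}_{|\kappa|\le K}H(\tfrac12)^3|H(\tfrac12+i\tau)|\ll K(K+\sqrt\tau)\tau^\varepsilon\qquad(1\le K\le\tau^{3/4}).\tag{5.3}
$$

**6.** We need the functional equation of [16] for both signs of the Kloosterman sums. We prescribe the test function on the Kloosterman side, so the convergence difficulty met in [16] does not arise.

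Let $\Phi$ be regular and rapidly decaying in $|\mathrm{Re}\,s|\le100$, and fix a sign $\eta$. For $z\in\mathbb C^4$ put $z_j^*=\frac12(z_1+z_2+z_3+z_4)-z_j$. Link the variables $s$ and $w$ by
$$
s+w=\tfrac12(z_1+z_2+z_3+z_4)-1,
$$
so that $1-z_j+s=z_j^*-w$. Define
$$
\Phi^\pm(w)=\Phi(s)\sum_{\eta_1\eta_2=\pm\eta}g_{\eta_1}(z_1-s,z_2-s)\,g_{\eta_2}(z_3-s,z_4-s),\tag{6.1}
$$
$$
h(\psi)=\int_{(1)}\Phi(s)\gamma^\eta(s)\,ds,\qquad h^*(\psi)=\sum_\pm\int_{(1/4)}\Phi^\pm(w)\gamma^\pm(w)\,dw.\tag{6.2}
$$

Suppose first that all $\mathrm{Re}\,z_j$ are close to $3$. By the Hecke relations and (1.6), $\mathbf S\,h\prod_jH(z_j)$ equals
$$
4\zeta(z_1+z_2)\zeta(z_3+z_4)\sum_c\sideset{}{^*}\sum_{a\bmod c}\int_{(1)}\frac{\Phi(s)}{c^{1+2s}}E\Big(z_1-s,z_2-s;\frac ac\Big)E\Big(z_3-s,z_4-s;\frac{\eta a^*}c\Big)ds.
$$
Move the contour to $\mathrm{Re}\,s=4$ and apply (1.7) twice. The new integrals form two expressions of the same shape, with $(z,\Phi,\eta)$ replaced by $(z^*,\Phi^\pm,\pm)$. They converge absolutely, as $\mathrm{Re}\,w$ is close to $1$. By (1.6) their sum is $\mathbf S\,h^*\prod_jH(z_j^*)$. The residues at $s=z_j-1$ are summed as in [16, (4.7)–(4.10)], and give
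$$
\mathcal R_1(z)=8\pi i\sum_{j=1}^4\frac{\Phi(z_j-1)}{\zeta(1+2z_j^*)}\prod_{k\ne j}\zeta(1-z_j+z_k)\prod_{\substack{k<l\\k,l\ne j}}\zeta(z_k+z_l).\tag{6.3}
$$

We continue this identity within the convex domain where all $\mathrm{Re}\,z_j$ and $\mathrm{Re}\,z_j^*$ lie in $(\frac13,4)$. There $\Phi^\pm(w)$ is regular for $-90\le\mathrm{Re}\,w\le\frac14$, and shifts to the left show that $h,h^*\ll(1+|\kappa|)^{-100}$, locally uniformly in $z$. So the cuspidal sums are regular.

As the $z_j$ cross the line $\mathrm{Re}\,z_j=1$, the Eisenstein integral acquires the terms [16, (2.8)]
$$
\mathcal R_0(z;h)=4\sum_{j=1}^4\frac{h(i(z_j-1))}{\zeta(3-2z_j)}\prod_{k\ne j}\zeta(z_k-z_j+1)\zeta(z_k+z_j-1).\tag{6.4}
$$
Here $h$ is continued analytically in the Eisenstein parameter $r$. The same happens on the dual side. For $\mathrm{Re}(ir)$ near $\frac12$, the value $h^*(r)$ is the expression (6.2) plus $2\pi i$ times the residue of its integrand at $w=ir$.

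Thus, when all $\mathrm{Re}\,z_j$ are close to $\frac12$,
$$
\begin{aligned}
\mathbf S\,h\prod_jH(z_j)&=\mathbf S\,h^*\prod_jH(z_j^*)+\mathcal R(z),\\
\mathcal R(z)&=\mathcal R_1(z)+\mathcal R_0(z^*;h^*)-\mathcal R_0(z;h).
\end{aligned}\tag{6.5}
$$
The Eisenstein integrals here are taken over real $r$. Both spectral expressions are regular in this region, and hence so is $\mathcal R$.

**7.** From now on $T$ is large, and negligible means $O(T^{-A})$. Fix a small $\delta>0$. Put
$$
\Delta=|T-t|,\qquad U=\Delta/G,\qquad Q=T\Delta,\qquad\Lambda=\log^3T,\qquad s_0=\tfrac12+it,
$$
and assume that
$$
\Delta\le T/10,\qquad G\ge T^\delta,\qquad T^\delta\le U\le T^{2/3}.\tag{7.1}
$$
Note that $Q/U=TG$.

We take $z=(s_0,s_0,s_0,1-s_0)$, with $\eta=+$ if $T<t$ and $\eta=-$ if $T>t$. Let $\gamma_T$ be the factor $\gamma$ of the Eisenstein series with parameter $T$, and put
$$
\Phi(s)=\frac1{i\sqrt\pi\,U}\exp\Big(\frac{(s-s_0)^2}{U^2}\Big)\frac{\gamma_T(s_0)}{\gamma_T(s)}\prod_{n=1}^{101}\prod_\pm\big(1-e^{(s-n\pm iT)^2}\big).\tag{7.2}
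$$
The last product serves only to cancel the poles of $1/\gamma_T(s)=\gamma_T(1-s)$ in $|\mathrm{Re}\,s|\le100$. In the disc $\mathcal D=\{|s-s_0|\le2U\Lambda\}$ it equals $1+O(e^{-\Delta})$, and $\Phi$ is regular there. For $s\in\mathcal D$ with bounded real part,
$$
\Phi(s)\ll U^{-1}Q^{1/2-\mathrm{Re}\,s}.\tag{7.3}
$$

Shifting both contours in (6.2) to real part $-90$ shows that $|\kappa|>T^{10}$ contributes $O(1)$ to each side of (6.5). For the other $\psi$ we truncate the integrals to $|\mathrm{Im}\,s-t|\le U\Lambda$, with a negligible error. The truncated contours will be moved within $\mathcal D$, and the Gaussian factor will make the horizontal segments negligible.

By the functional equation, the left side of (6.5) is $\mathbf S\,\omega\,|H(s_0)|^4$, with $\omega(\psi)=h(\psi)/\gamma(s_0)$. Put
$$
y=\frac{\kappa^2-T^2}{T^2-t^2}.
$$
We claim that
$$
\omega(\psi)=(1+o(1))\exp(-\tfrac14U^2y^2)+O(T^{-A}).\tag{7.4}
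$$

Begin on the critical line. If $y<-\frac32$, then either $\gamma^\eta=0$, or $|\kappa|$ and $T$ lie on opposite sides of $t$ with $\big||\kappa|-t\big|\gg\Delta$. In the latter case our choice of $\eta$ makes $\gamma^\eta(s)$ exponentially small in $\Delta$. So we may assume that $y\ge-\frac32$.

The quotient $f(s)=\gamma^\eta(s)/\gamma_T(s)$ is bounded on the critical line. It satisfies $f(s+2)=\rho(s)\rho(s+1)f(s)$, where, in $\mathcal D$,
$$
\rho(s)=\frac{s^2+\kappa^2}{s^2+T^2}=1+y\big(1+O(\Lambda/G)\big).
$$
If $y\le-U^{-1}\log^2T$, then $|\rho|\le1-\frac14|y|$, and we move the contour to the right by an even integer $\asymp U$. If $y\ge U^{-1}\log^2T$, then $|\rho|\ge1+\frac12y$, there is no pole in $\mathcal D$, and we move the same distance to the left. In either case we gain a factor $\exp(-c\log^2T)$, so $\omega$ is negligible.

Now let $|y|<U^{-1}\log^2T$. Up to a factor $1+O(e^{-\Delta})$, the function $f(s)\gamma_T(s_0)/\gamma(s_0)$ equals $f_1(s)/f_1(s_0)$ in $\mathcal D$, where
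$$
f_1(s)=\frac{\Gamma(s+i\kappa)\Gamma(s-i\kappa)}{\Gamma(s+iT)\Gamma(s-iT)} .
$$
By Stirling's formula,
$$
\frac{f_1'}{f_1}(s)=\log\rho(s)+O(|y|/\Delta)=y+O\big(y^2+|y|\Lambda/G\big).
$$
Hence $f_1(s)/f_1(s_0)=e^{y(s-s_0)}(1+O(\Lambda^3T^{-\delta}))$ in $\mathcal D$. Moving the contour to $\mathrm{Re}(s-s_0)=-\frac12yU^2$, we obtain (7.4).

If $|\kappa_j-T|\le G$, then $U|y|\ll1$. Taking real parts in (6.5), we conclude that
$$
\sum_{|\kappa_j-T|\le G}\alpha_j|H_j(\tfrac12+it)|^4\ll1+\Big|\mathbf S\,h^*\prod_jH(z_j^*)\Big|+|\mathcal R(z)|.\tag{7.5}
$$

**8.** On the dual side we have $z^*=(\frac12,\frac12,\frac12,\frac12+2it)$ and $s=it-w$. Each of $\Phi^\pm(w)$ is a sum of two terms of the form
$$
4(2\pi)^{4w-2-2it}\,\Phi(it-w)\,\Gamma(\tfrac12-w)^3\,\Gamma(\tfrac12+2it-w)\,u_1u_2,\tag{8.1}
$$
where $u_1\in\{1,\sin\pi w\}$ and $u_2\in\{\cosh\pi t,\sin\pi(w-it)\}$. For $|\mathrm{Im}\,w|\le U\Lambda$ and bounded $\mathrm{Re}\,w$, away from the poles, (7.3) gives
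$$
\Phi^\pm(w)\ll U^{-1}Q^{1/2}\Big(\frac\Delta{(1+|w|)^3}\Big)^{\mathrm{Re}\,w}.\tag{8.2}
$$

If $|\kappa|\ge2U\Lambda$, then by (1.3) and (8.2) each unit shift to the left gains a factor $\gg G/\Lambda$, and no pole is met. So $h^*(\psi)$ is negligible. The same holds for holomorphic forms of sufficiently large weight $2k$, as $\gamma^+(w)$ is regular for $\mathrm{Re}\,w>\frac12-k$.

For the finitely many remaining holomorphic forms, we use the line $\mathrm{Re}\,w=0$ and the convexity bound for $H(\frac12+2it)$. They contribute $\ll U^{-1}Q^{1/2}T^{1/2+\varepsilon}\ll T^{1+\varepsilon}G$.

For real $\kappa$ with $|\kappa|\le2U\Lambda$, we claim that
$$
h^*(\psi)\ll T^\varepsilon U^{-1}Q^{1/2}(1+|\kappa|)^{-1/2}.\tag{8.3}
$$
Take $\kappa\ge0$ and $w=1/\log T+i\sigma$, and remove the factor $U^{-1}Q^{1/2}$. The integrand is then
$$
\ll\big((1+|\sigma+\kappa|)(1+|\sigma-\kappa|)\big)^{-1/2}\log^2T.
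$$
This settles the case $\kappa\le\Lambda^2$. It also covers the part of the integral within distance $\Lambda$ of $0$ and $\pm\kappa$.

On each remaining interval, Stirling's formula shows that every term of the integrand is either negligible or of the form
$$
a(\sigma)e^{i\Theta(\sigma)}\Big(1+O\Big(\frac1{|\sigma|}+\frac1{\big||\sigma|-\kappa\big|}\Big)\Big),\qquad
\Theta'(\sigma)=\log\left|\frac{(\sigma^2-\kappa^2)\big((t-\sigma)^2-T^2\big)}{\sigma^3(2t-\sigma)}\right|.
$$
The amplitude $a(\sigma)\ll|\sigma^2-\kappa^2|^{-1/2}$ is a Gaussian times a product of real powers of linear functions. Thus $a$ and $\Theta'$ have $O(1)$ intervals of monotonicity. The error terms contribute $O(\kappa^{-1/2})$.

Where $\big||\sigma|-\kappa\big|\ge\kappa/100$, we have $a\ll1/\kappa$ and $\Theta'\ge\log(G/\Lambda)-O(1)\ge1$. The first derivative test gives $O(1/\kappa)$.

On a dyadic range $\big||\sigma|-\kappa\big|\asymp Y\le\kappa/100$, we have $a\ll(\kappa Y)^{-1/2}$ and
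$$
|\Theta''(\sigma)|=\Big|\frac1{\sigma-\kappa}+\frac1{\sigma+\kappa}-\frac3\sigma+O\Big(\frac1\Delta\Big)\Big|\asymp\frac1Y .
$$
The second derivative test gives $O(\kappa^{-1/2})$. This proves (8.3).

Apply (5.3), with $\tau=2t$, to the dyadic ranges of $|\kappa|\le2U\Lambda$. This is allowed by (7.1), and gives
$$
\mathbf S\,h^*\prod_jH(z_j^*)\ll T^\varepsilon\big(TG+U^{-1/2}Q^{1/2}(U+\sqrt T)\big)\ll T^\varepsilon\Big(TG+\frac Q{\sqrt{TG}}\Big).\tag{8.4}
$$

It remains to show that
$$
\mathcal R(z)\ll T^{1+\varepsilon}G.\tag{8.5}
$$
By the maximum principle we may replace $z$ by $z+(1,2,3,4)\xi$, with $|\xi|=1/\log T$. Then $z^*$ is shifted by $(4,3,2,1)\xi$. Every argument of $\zeta$ in (6.3) and (6.4) stays at distance $\gg1/\log T$ from $1$, and (8.2) remains valid.

In $\mathcal R_1$, the term $j=4$ is negligible because of the Gaussian. In the other terms the zeta-factors are $\ll T^\varepsilon$, and $\Phi(z_j-1)\ll Q/U=TG$ by (7.3).

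In $\mathcal R_0(z;h)$ we have $r=\pm t+O(1)$. Then $\rho(s)\ll\Lambda/G$ in $\mathcal D$, and a shift to the right shows that $h(r)$ is negligible.

In $\mathcal R_0(z^*;h^*)$, the term $j=4$ has $r=-2t+O(1)$. Its integral is negligible by a shift to the left, and its residue is negligible because of the Gaussian.

For $j\le3$, the zeta-factors are $\ll T^{1/2+\varepsilon}$ in total, the only large one being $\zeta(z_4^*+z_j^*-1)$. The integral over $\mathrm{Re}\,w=\frac14$ is $\ll U^{-1}Q^{1/2}\Delta^{1/4}$ by (8.2). The residue is taken at $w=1-z_j^*$, which is at distance $\gg1/\log T$ from the poles of $\Phi^\pm$. It is therefore $\ll U^{-1}Q^{1/2}\Delta^{1/2}\log^3T$. Since $U^{-1}(Q\Delta T)^{1/2}=TG$, we obtain (8.5).

Combining (7.5), (8.4) and (8.5), we find that, under (7.1),
$$
\sum_{|\kappa_j-T|\le G}\alpha_j|H_j(\tfrac12+it)|^4\ll T^\varepsilon\Big(TG+\frac{T\Delta}{\sqrt{TG}}\Big).\tag{8.6}
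$$

**9.** Now let $1\le G\le T$ and $\Delta\le T/10$ be arbitrary, and put
$$
G_1=T^\delta\max\big(G,\ (T\Delta)^{2/3}/T\big).
$$
If $\Delta<G_1T^\delta$, we use (1.5). Otherwise (7.1) holds with $G_1$ in place of $G$, and we use (8.6) for the longer interval. In both cases the moment is $\ll T^{1+\delta+\varepsilon}G_1$, and $\delta$ is arbitrary.

For an individual form, take $T=\kappa_j$ and $G=1$, and use the first bound in (1.4). When $\big||t|-\kappa_j\big|>\kappa_j/10$, the analytic conductor is $\asymp(\kappa_j+|t|)^2$, and the second bound in (1.4) applies instead. We have proved:

**Theorem.** *Let $1\le G\le T$ and $|t-T|\le T/10$. Then*
$$
\sum_{|\kappa_j-T|\le G}\alpha_j|H_j(\tfrac12+it)|^4\ll_\varepsilon T^\varepsilon\Big(TG+\big(T|t-T|\big)^{2/3}\Big).\tag{9.1}
$$
*Moreover, for every $j$ and every real $t$, with $Q=(1+|t-\kappa_j|)(1+|t+\kappa_j|)$,*
$$
H_j(\tfrac12+it)\ll_\varepsilon\big(Q^{1/6}+\kappa_j^{1/4}\big)Q^\varepsilon.\tag{9.2}
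$$
*In particular, the Weyl bound $H_j(\frac12+it)\ll_\varepsilon Q^{1/6+\varepsilon}$ holds whenever $\big||t|-\kappa_j\big|\ge\kappa_j^{1/2}$.*

For $|t-T|\le T^{1/2}$, the estimate (9.1) is the mean Lindelöf bound on intervals of length one. At $\big||t|-\kappa_j\big|=\kappa_j^{1/3}$, where (1.4) gives only the convexity exponent, (9.2) gives the Burgess exponent $\frac3{16}$.

CONCLUDING REMARK. The theorem does not give the Weyl bound for $\big||t|-\kappa_j\big|<\kappa_j^{1/2}$, and at $t=\pm\kappa_j$ it returns only the convexity bound. Subconvexity at those points is contained in the work of Michel and Venkatesh [14]. Yang's bound [19] remains stronger than (9.2) for $\big||t|-\kappa_j\big|<\kappa_j^{1/29}$. For Rankin–Selberg $L$-functions of two varying Maass forms, Wang [17] has obtained a mean Lindelöf bound on intervals of length $T^{1/3+\varepsilon}$. As in [9], that length does not decrease when the conductor drops.

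Several steps above rest on ideas of others. Dual moments with three central values and one twisted value occur in [14], [2] and [19]; our use of the root number to make the original moment positive follows Blomer and Khan [2]. Versions of the functional equation for both signs are treated by Blomer, Li and Miller [3].

Humphries and Khan [7] used Hölder's inequality and non-negativity to separate a mixed moment into a high moment of central values and a moment accessible to Motohashi's formula. They also pointed to the use that could be made of a sharp fifth moment. Section 3 is a form, uniform in $\tau$, of the passage from cubic moments to the fourth moment of $\zeta$ found in [15] and [5].

Section 5 follows the approach to the fifth moment of Kıral and Young [13], Blomer and Khan [1], and Khan [11]. The bound in [11] loses a power of $K$ through the exceptional eigenvalues, which would spoil the exponent $\frac16$. Section 4 avoids this loss by the level-switching recursion of Deshouillers and Iwaniec [6], which Watt [17] developed further for divisor-like coefficients.
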